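\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{review}[theorem]{Review}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{notation-and-remark}[theorem]{Notation and Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
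\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Free denoising at the microscopic scale]{Free denoising at the microscopic scale: universality of eigenvalues and overlaps for polynomials in random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y=P(X_1,\ldots,X_n)$ be a selfadjoint polynomial in independent unitarily invariant matrices with bounded spectra. We assume that $P$ is non-composite and involves at least two variables, and that no limiting spectrum consists of only a few points. We prove bulk universality for $Y$: at all energies of the absolutely continuous spectrum outside a set of vanishing measure, the rescaled eigenvalues converge to the sine process. Jointly with this, the rescaled squared overlaps with any given eigenvector of the signal $X_1$ become independent exponential variables, whose mean is the overlap function of Fevrier, Nica and Szpojankowski. No regularity of the spectra and no stability hypothesis is needed. The proof uses free denoisers to reduce the loop equations of $Y$ to those of the GUE.
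\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem description.}
Let $D_1,\ldots,D_n$ be deterministic real diagonal $N\times N$ matrices, bounded in norm uniformly in $N$, whose eigenvalue distributions converge to $\mu_1,\ldots,\mu_n$. For independent Haar unitaries $U_k$ and a selfadjoint non-commutative polynomial $P$, put
\[
X_k=U_kD_kU_k^*,\qquad Y=P(X_1,\ldots,X_n).
\]
We regard $X_1$ as a signal, the other matrices as noise, and $Y$ as the observation. By Voiculescu's theorem \cite{Voi91}, the $X_k$ converge in joint moments, in probability, to free variables $x_k$ generating a tracial $W^*$-probability space $(\mathcal A,\varphi)$. Write $y=P(x_1,\ldots,x_n)$.

Fevrier, Nica and Szpojankowski \cite{FNS} study two objects in this limit. The \emph{free denoiser} of an element $q$ is the function $h_q$ with $E(q\mid y)=h_q(y)$. The \emph{overlap function} is the kernel $o$ with
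\begin{equation}\label{eq:overlap}
h_{f(x_1)}(t)=\int f(s)\,o(s,t)\,d\mu_1(s).
\end{equation}
Its name comes from the numbers $N|\langle u,v\rangle|^2$, where $u$ and $v$ are eigenvectors of signal and observation \cite[Example 3.5]{FNS}. Convergence in moments, however, only sees averages of these numbers over a positive fraction of all eigenvectors. It says nothing about a single overlap, or about the position of an eigenvalue relative to its neighbours. In this paper we determine both.

\subsection{Description of results -- eigenvalues and overlaps.}
Write $P=\sum_wP_w\,w$ as a sum over words, let $\bar w$ denote the reversed word, and put
\[
d=1+\operatorname{rank}\,(P_{\bar vw})_{v,w\text{ non-empty words}}.
\]
One calls $P$ \emph{composite} if $P=f(P_0)$ for a non-commutative polynomial $P_0$ and some $f\in\bC[t]$ of degree at least $2$. The following is assumed throughout.

\medskip
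\noindent\textbf{Hypothesis (H).} \emph{$P$ is not composite and involves at least two variables. The support of each $\mu_k$ has more than $d$ points.}
\medskip

Let $\rho$ be the density of the absolutely continuous part of the distribution $\mu_y$ of $y$, and let $\cE=\{\rho>0\}$. Let $\lambda_j$ and $v_j$ be the eigenvalues and orthonormal eigenvectors of $Y$. The $\ell$-th column $u_\ell$ of $U_1$ is an eigenvector of $X_1$, with eigenvalue denoted $s_\ell$. For $t\in\cE$ consider the point process
\[
\Theta_{N,t,\ell}=\sum_{j=1}^N\delta_{\left(N\rho(t)(\lambda_j-t),\ N|\langle u_\ell,v_j\rangle|^2\right)}
\quad\text{on }\bR\times[0,\infty).
\]
For $c\ge0$, let $\mathrm{Sine}[c]$ be the law of the determinantal process with kernel $\frac{\sin\pi(\xi-\xi')}{\pi(\xi-\xi')}$, whose points carry independent exponential marks of mean $c$. Fix a bounded metric $\mathbf d$ for convergence in law of point processes.

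\begin{theorem}\label{thm:main}
Assume (H). There is a function $o(s,t)\ge0$, rational in $s$ without real poles, which satisfies \eqref{eq:overlap} for almost every $t\in\cE$, and for which
\[
\lim_{N\to\infty}\int_{\cE}\ \max_{1\le\ell\le N}\ \mathbf d\bigl(\operatorname{Law}(\Theta_{N,t,\ell}),\ \mathrm{Sine}[o(s_\ell,t)]\bigr)\,dt=0 .
\]
\end{theorem}

\begin{remark}
$1^o$ The theorem covers $x_1+x_2$, $x_1x_2x_1$, $x_1x_2+x_2x_1$, $i[x_1,x_2]$ and $x_1^2+x_2^2$. For $x_1+x_2$ one has $d=1$, so (H) only excludes point masses, as in \cite[Theorem 1.1]{FNS}. Our formula \eqref{eq:o} for $o$ then reduces to the one given there.

\noindent$2^o$ By conditioning on the spectra, one gets sine-kernel universality for polynomials in independent GUE and complex Wishart matrices.

\noindent$3^o$ The distance is taken at fixed $t$, before integrating. Thus universality holds at each fixed energy outside a set of measure $o(1)$. We do not locate this set or give a rate, and we treat only the unitary symmetry class.

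\noindent$4^o$ Some condition on $P$ is needed. The spectrum of $X_1$ is deterministic, and squaring a matrix superimposes two different parts of its spectrum.
\end{remark}

\subsection{Description of results -- matrix denoising.}
By \cite[Corollary 9.3]{FNS}, no fixed continuous function of $Y$ does asymptotically better than the free denoiser. One step in the proof of Theorem \ref{thm:main} extends this to all estimators. We write $\tr=\frac1N\Tr$.

\begin{proposition}\label{prop:bayes}
Assume (H) and let $\mu_y$ be absolutely continuous. For every non-commutative polynomial $q$,
\[
\lim_{N\to\infty}\ \inf_F\ \bE\tr|q(X)-F(Y)|^2=\|q(x)-h_q(y)\|_2^2,
\]
where $F$ runs over all measurable matrix-valued maps.
\end{proposition}

\subsection{Why free denoisers govern the local statistics.}
Integration by parts gives a loop equation for $Y$. It is not closed, since it involves traces $\tr(q(X)(z-Y)^{-1})$ for several polynomials $q$. We show that on the absolutely continuous spectrum, $q-h_q(y)$ is an $L^2$-limit of commutators with $y$. Hence $q(X)$, compressed to the eigenvectors near a typical energy $t$, is close to the scalar $h_q(t)$. The weak type $(1,1)$ inequality for Cauchy transforms controls the resulting errors on all scales at once, so no quantitative estimate is required. The loop equation then becomes that of the GUE, multiplied by a positive number $\sigma(t)$ built from free denoisers.

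\subsection{Relation to earlier work.}
Averaged overlaps were computed in \cite{LP,BABP,FNS}, and a method for computing free denoisers of general polynomials is given in \cite{CLS}. Optimality among estimators of bounded degree, for additive noise, is studied in \cite{Sem}.

Local universality is known for linear models. For a GUE summand it goes back to Johansson \cite{Joh}. For $X_1+X_2$ it was proved under regularity assumptions by Che and Landon \cite{CL}, using local laws such as \cite{BES}. Gaussian fluctuations of eigenvectors are known for Wigner and deformed Wigner matrices \cite{BY,Ben}. For non-linear polynomials in Wigner matrices there are local laws: Anderson \cite{And} treats the anticommutator, and Erd\H os, Kr\"uger and Nemish \cite{EKN} treat general polynomials under boundedness and stability assumptions on the linearization. We know of no earlier universality theorem for general polynomials.

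Several ideas are borrowed. Linearization combined with subordination is the method of \cite{BMS}, and minimal linearizations are used in \cite{EKN}. Lemma \ref{lem:irred} is a version of the correspondence between irreducible polynomials and irreducible pencils from \cite{HKV}. Discarding commutators is the usual mechanism of quantum ergodicity, see e.g.\ \cite{AL}. Microscopic limits of Cauchy transforms are studied in \cite{AW}. The principle that limiting loop equations determine the local statistics has been put forward by Bourgade and Huang \cite{BH}; we use no result of theirs. We identify the limit by conditioning on the points outside a window, in the spirit of \cite{ERSY}, and applying a theorem of Kuijlaars and Mi\~na-D\'iaz \cite{KM}.

\subsection{Organization of the paper.}
Section \ref{sec:review} reviews the results we quote. Sections \ref{sec:lin} and \ref{sec:free} concern the free limit, and Section \ref{sec:transfer} transfers their conclusion to matrices. Section \ref{sec:loop} derives the loop equation and a local law. Theorem \ref{thm:main} is proved for eigenvalues in Section \ref{sec:eig} and for overlaps in Section \ref{sec:vec}.

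\section{Review of background results}\label{sec:review}

Let $\cR=\bC\langle x_1,\ldots,x_n\rangle$. We use the same letter for a polynomial and for its value at $x$ or at $X$.

\begin{review}[Cauchy transforms, {\cite[Chapters I--III]{Gar}}]\label{rev:cauchy}
The Cauchy transform $G_\nu(z)=\int(z-t)^{-1}d\nu(t)$ of a complex measure satisfies
\begin{equation}\label{eq:weak}
\bigl|\{t:\sup\nolimits_{\eta>0}|G_\nu(t+i\eta)|>\lambda\}\bigr|\le C\|\nu\|/\lambda .
\end{equation}
It belongs to the field of functions of \emph{bounded type} on $\bC^+$, that is, quotients of bounded analytic functions. A non-zero function of bounded type has finite non-zero boundary values almost everywhere.

For $q\in\cR$ put $G_q(z)=\varphi(q(z-y)^{-1})$ and $G=G_1$. Then $G_q$ is the Cauchy transform of $h_q\mu_y$. So for almost every $t\in\cE$ and all $q$,
\begin{equation}\label{eq:jump}
G_q(t+i0)-G_q(t-i0)=-2\pi i\,h_q(t)\rho(t).
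\end{equation}
Consequently there is a number $c_q(t)$ such that, for both signs,
\begin{equation}\label{eq:cq}
G_q(t\pm i0)=h_q(t)\,G(t\pm i0)+c_q(t).
\end{equation}
\end{review}

\begin{review}[Liberation derivation, \cite{Voi99}]
Let $\delta_k:\cR\to\cR\otimes\cR$ be the derivation with $\delta_kx_k=x_k\otimes1-1\otimes x_k$ and $\delta_kx_j=0$ for $j\ne k$. A \emph{reduced product} is a non-empty product of centred one-variable polynomials in which neighbouring variables differ. Let $w$ be $1$, or a reduced product not starting with $x_k$. Freeness gives
\begin{equation}\label{eq:lib1}
(\varphi\otimes\mathrm{id})\,\delta_k(f(x_k)w)=\mu_k(f)\,w-f(x_k)w,\qquad f\in\bC[s].
\end{equation}
Such elements span $\cR$, so
\begin{equation}\label{eq:lib}
(\varphi\otimes\varphi)\circ\delta_k=0 .
\end{equation}
This identity extends to products containing $(z-y)^{-1}$ and $(z'-y)^{-1}$, by expansion at infinity and analytic continuation.
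\end{review}

\begin{review}[Factorization in $\cR$]\label{rev:alg}
Every left ideal of $\cR$ is a free left module \cite{Cohn}. If $P$ is neither constant nor composite, then $t-P$ is irreducible in $\cR$ for all but finitely many $t\in\bC$. This is Vol\v ci\v c's free Bertini theorem \cite{Vol}.
\end{review}

\begin{review}[Conditional ensembles, \cite{KM}]\label{rev:KM}
Let $(p_j)_{j\in\mathbb Z}$ be strictly increasing, with $p_j/j\to1$ as $j\to\pm\infty$, and suppose that $\sum_{0<|p_j|<\Lambda}1/p_j$ converges as $\Lambda\to\infty$. Let $k$ be the number of $p_j$ in $[-\Lambda,\Lambda]$. Consider the probability density on $[-\Lambda,\Lambda]^k$ proportional to
\begin{equation}\label{eq:ope}
\prod_{j<l}(\xi_j-\xi_l)^2\ \prod_{j=1}^k\ \prod_{|p_l|>\Lambda}(1-\xi_j/p_l)^2,
\end{equation}
the infinite product being a principal value. As $\Lambda\to\infty$, the correlation kernel of this ensemble converges locally uniformly to the sine kernel. In particular, the ensemble converges in law to the sine process.
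\end{review}

\begin{review}[Helffer--Sj\"ostrand formula, \cite{Dav}]\label{rev:HS}
Put $\kappa_w(\xi)=(w-\xi)^{-1}$. Every $g\in C_c^\infty(\bR)$ can be written as $g=\int_\bC\kappa_w\,\lambda_g(w)\,d^2w$, where $\lambda_g$ has compact support, $\lambda_g(w)=O(|\im w|^3)$ and $\int\lambda_g=0$. We write $g[\xi,\xi']$ for the divided difference, equal to $g'(\xi)$ when $\xi=\xi'$. Note that $\kappa_w[\xi,\xi']=\kappa_w(\xi)\kappa_w(\xi')$.
\end{review}

\section{An irreducible linearization}\label{sec:lin}

\begin{notation-and-remark}
Let $\cR_+$ be the span of the non-empty words, with the Hermitian form $\langle v,w\rangle=P_{\bar vw}$. Left multiplication by $x_k$ is symmetric for this form, and words of length at least $\deg P$ lie in its radical. The quotient by the radical has dimension $d-1$, and we identify it with $\bC^{d-1}$. Let $J$ be the invertible Hermitian matrix of the form, $N_k$ the matrix of multiplication by $x_k$, and $\beta_k$ the class of $x_k$. The $N_k$ are jointly nilpotent, and
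\[
P_{x_jx_{k_1}\cdots x_{k_r}x_l}=\beta_j^*JN_{k_1}\cdots N_{k_r}\beta_l .
\]
Define
\begin{gather*}
b(z)=\begin{pmatrix}z-P(0)&0\\0&J\end{pmatrix},\qquad
a_k=a_k^*=\begin{pmatrix}P_{x_k}&\beta_k^*J\\J\beta_k&JN_k\end{pmatrix},\\
L(z)=b(z)-\sum_ka_kx_k,\qquad
V=\begin{pmatrix}1\\(1-\sum N_kx_k)^{-1}\sum\beta_kx_k\end{pmatrix}.
\end{gather*}
The entries of $V$ are polynomials of degree less than $\deg P$. They are linearly independent, because the classes of the words span $\bC^{d-1}$. Let $e$ be the first basis vector of $\bC^d$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
L(z)V=e\,(z-P),\qquad \sR(z):=L(z)^{-1}=V(z-P)^{-1}V^*+W,
\end{equation}
where $W=W^*$ is a matrix of polynomials independent of $z$. Apply $\delta_k$ to $z-P=V^*L(z)V$. Since $e^*V=1$, the terms in which it acts on $V$ or $V^*$ vanish, and
\begin{equation}\label{eq:deltaP}
\delta_kP=V^*a_k(x_k\otimes1-1\otimes x_k)V .
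\end{equation}
If $a_k=0$, then $x_k$ does not occur in $P$. So at least two of the $a_k$ are non-zero, and after relabelling the noise variables we assume $a_2\ne0$.
\end{notation-and-remark}

\begin{lemma}\label{lem:irred}
Let $t\ne P(0)$ and let $t-P$ be irreducible. If a subspace $\cV\subseteq\bC^d$ satisfies $\dim(b(t)\cV+\sum_ka_k\cV)\le\dim\cV$, then $\cV=0$ or $\cV=\bC^d$.
\end{lemma}

\begin{proof}
The matrix $b(t)$ is invertible, so $\cV$ is invariant under all $A_k=b(t)^{-1}a_k$. Put $f=t-P$ and $e'=b(t)^{-1}e$, so that $V=\sum A_kx_kV+e'f$. Suppose $\cV\ne\bC^d$, and let $C$ be a surjective matrix with kernel $\cV$. Then $CA_k=A_k'C$ for some matrices $A_k'$, and
\[
CV=\sum_kA_k'x_k\,CV+Ce'f .
\]
Let $I$ be the left ideal generated by $f$ and the entries of $CV$. By this relation, $I/\cR_+I$ is spanned by $f$. Since $I$ is free, it has rank one, say $I=\cR g$. Now $g$ is a right factor of $f$, and also of a non-zero polynomial of smaller degree. As $f$ is irreducible, $g$ is a scalar. Hence $1=q\,CV+q_0f$ for some row $q$ of polynomials and some $q_0\in\cR$.

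In formal power series we have $Vf^{-1}=\sum_wA_we'\,w$, where $A_w$ is the product of the $A_k$ along $w$. The vectors $A_we'$ span $\bC^d$, since the entries of $Vf^{-1}$ are linearly independent. Moreover
\[
Vf^{-1}=(Vq)\,C\,Vf^{-1}+Vq_0 .
\]
Let $w$ be longer than the degrees of $Vq$ and $Vq_0$. Comparing the coefficients of all words $ww'$ gives $A_w=\sum_{w=w_1w_2}(Vq)_{w_1}CA_{w_2}$. This matrix vanishes on $\cV$. So if $\cV\neq0$, there is $v\ne0$ with $a_kv=0$ for all $k$.

Write $v=(v_0,v_1)$, where $v_1$ is the class of $\sum_uc_uu\in\cR_+$. The equations $a_kv=0$ say that $v_0P_w+\sum_uc_uP_{wu}=0$ for every non-empty word $w$. A longest word occurring in $P$ gives $v_0=0$. Then $\sum c_uu$ lies in the radical, so $v=0$, a contradiction.
\end{proof}

\section{Free denoisers and commutators}\label{sec:free}

\subsection{Subordination on the real line.}
We apply $\varphi$ entrywise to matrices. Let $\Gamma:\bC[s]\to M_d(\bC)$ be linear, for instance a matrix-valued measure. It can be multiplied on either side by matrix polynomials in $s$, with the rule $(s\Gamma)[f]=\Gamma[sf]$. We also put $\Gamma^*[f]=\Gamma[\bar f]^*$.

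\begin{notation-and-remark}
For non-real $z$ let
\[
M=\varphi(\sR(z)),\qquad\Gamma_k[f]=\varphi(f(x_k)\sR(z)).
\]
As $z\to\infty$, the matrices $b(z)^{-1}a_k$ tend to a jointly nilpotent family, so $Mb(z)$ tends to a unipotent matrix. Hence $\det M\not\equiv0$. Where $M$ is invertible, put
\[
\omega_k=(1+a_k\Gamma_k[s])M^{-1},\qquad K_k(s)=\omega_k-sa_k,\qquad K_k^*(s)=\omega_k^*-sa_k .
\]
Applying \eqref{eq:lib} to $f(x_k)\sR(z)$ gives
\[
\mu_k(f)M-\Gamma_k[f]+\Gamma_k[sf]\,a_kM-\Gamma_k[f]\,a_k\Gamma_k[s]=0,
\]
that is, $\Gamma_kK_k=\mu_k$. The case $f=1$ reads $M\omega_k=1+\Gamma_k[s]a_k$, and so $\omega_k(\bar z)=\omega_k(z)^*$. Taking adjoints, and using $\varphi(L\sR)=1$, we obtain
\begin{gather}
\Gamma_kK_k=K_k\Gamma_k=\mu_k,\qquad(\det K_k)\,\Gamma_k=(\adj K_k)\,\mu_k,\label{eq:sub}\\
\Sigma_k:=\omega_k-M^{-1}=a_k\Gamma_k[s]M^{-1}=M^{-1}\Gamma_k[s]a_k,\qquad\omega_k=b-\sum_{j\ne k}\Sigma_j.\label{eq:Sigma}
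\end{gather}
These identities persist at real points where the boundary values exist and $M$ is invertible. The polynomial $\det K_k$ is not zero. Otherwise some polynomial row vector $r(s)$ without zeros would satisfy $rK_k=0$, hence $r\mu_k=0$. We may thus define the rational function $g_k(s)=K_k(s)^{-1}$.
\end{notation-and-remark}

\begin{definition}
A point $t\in\cE$ is \emph{regular} if Lemma \ref{lem:irred} applies to it, \eqref{eq:jump} holds for all $q$, and the boundary value of $M$ at $t+i0$ is invertible and lies, for each $k$, in the linear span of the coefficients of $\adj K_k$. This span is also the span of the matrices $g_k(\zeta)$ with $\zeta$ non-real and not a pole.
\end{definition}

\begin{lemma}
Almost every $t\in\cE$ is regular.
\end{lemma}

\begin{proof}
In view of Reviews \ref{rev:cauchy} and \ref{rev:alg}, only the condition on the span needs proof. For non-real $z$, \eqref{eq:sub} says that $E(\sR(z)\mid x_k)=g_k(x_k)$. Hence $M=\int g_k\,d\mu_k$ lies in the span. This is the solvability of a linear system whose coefficients are functions of bounded type, for all $z\in\bC^+$ outside a discrete set. By comparing ranks, the system has a solution in the field of such functions. Now take boundary values.
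\end{proof}

\subsection{Products of two resolvents.}
Fix a regular $t$. From now on $b,M,\Gamma_k,\omega_k$ denote values at $t+i0$. For $z=t+i\eta$ and $q\in\cR$ put
\[
r=(z-y)^{-1},\qquad F_q=\eta\,\sR(z)e\,q\,e^*\sR(z)^*=\eta\,Vr\,q\,r^*V^* .
\]
Since $\eta\|r\|_2^2\to\pi\rho(t)$, the entries of $F_q$ are bounded in $L^1(\varphi)$. Take any sequence $\eta\to0$ along which $B_q(q')=\lim\varphi(q'F_q)$ exists for all $q,q'\in\cR$. By \eqref{eq:jump},
\begin{equation}\label{eq:corner}
e^*B_q(1)e=e^*B_1(q)e=\pi\rho(t)h_q(t).
\end{equation}

Let $q=q^*$ and $B=B_q$, and let $w$ be as in \eqref{eq:lib1}. Apply \eqref{eq:lib} to $fwF_q$, where $f=f(x_k)$. The term containing $\delta_kq$ is $\eta$ times a sum of products of two convergent factors, so it disappears in the limit. With $1+a_k\Gamma_k[s]^*=\omega_k^*M^*$, the other terms give
\begin{multline}\label{eq:star}
\bigl(B(fw)\,\omega_k^*-B(x_kfw)\,a_k\bigr)M^*\\
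=\mu_k(f)B(w)+\varphi(x_kfw\sR)\,a_kB(1)-\varphi(fw\sR)\,a_kB(x_k).
\end{multline}
For $w=1$ the right-hand side is $\Gamma_k[f](\omega_kB(1)-a_kB(x_k))$. Also $\varphi(L(z)F_q)\to0$. It follows that the measures $\nu_k^q[f]=B_q(f(x_k))$ form a solution in the following sense.

\begin{definition}
A \emph{solution} is a family of Hermitian matrix-valued measures $\nu_k$ on $\supp\mu_k$, with a common total mass $S$, such that
\[
bS=\sum_ka_k\nu_k[s]\qquad\text{and}\qquad\nu_kK_k^*=\Gamma_k\Pi_k\quad\text{for some matrices }\Pi_k .
\]
\end{definition}

For any solution, \eqref{eq:sub} gives
\begin{equation}\label{eq:KnuK}
K_k\nu_kK_k^*=\Pi_k\,\mu_k,\qquad\Pi_k=\Pi_k^*,\qquad K_k\nu_k=\Pi_k\Gamma_k^* .
\end{equation}
Noting that $M^{-1}-K_k=sa_k-\Sigma_k$, define
\[
Q_k=\int(M^{-1}-K_k)\,d\nu_k\,(M^{-1}-K_k)^*=M^{-1}S(M^{-1})^*-\Pi_k .
\]
By \eqref{eq:Sigma}, $Q_k$ vanishes on $\ker a_k$. Evaluating the last identity of \eqref{eq:KnuK} at $f=1$ and summing over $k$ gives $\sum\Pi_kM^*=(n-1)M^{-1}S$. Therefore
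\begin{equation}\label{eq:PiQ}
\Pi_k=\sum_{j\ne k}Q_j .
\end{equation}

\begin{lemma}\label{lem:positive}
If a solution has $S\ne0$ and all $\nu_k\ge0$, then $S$ is invertible and $\ker Q_k=\ker a_k$ for every $k$.
\end{lemma}

\begin{proof}
We drop the index $k$ where possible. Let $\zeta$ be non-real and not a pole of $g$. From $K(s)=K(\zeta)+(\zeta-s)a$ and \eqref{eq:KnuK} we get
\begin{equation}\label{eq:dagger}
\nu+(\zeta-s)\,g(\zeta)a\,\nu=g(\zeta)\Pi\,\Gamma^* .
\end{equation}

Let $Sv=0$. By positivity $v^*\nu=0$, hence $v^*\Gamma\Pi=0$. By \eqref{eq:sub}, the polynomial $v^*(\adj K)\Pi$ vanishes on $\supp\mu$, and by (H) it vanishes identically. Now \eqref{eq:dagger} gives $v^*g(\zeta)a\nu=0$ for every $\zeta$. By regularity, $v^*Ma_k\nu_k=0$. It follows that $v^*Ma_kS=0$ for all $k$, and that $v^*MbS=0$. Thus $b$ and all $a_k$ map the range $\cV$ of $S$ into $M^{-1}\cV$. By Lemma \ref{lem:irred}, $S$ is invertible.

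Next let $Qv=0$. By positivity, $v^*M^{-1}\nu=v^*K\nu=v^*\Pi\Gamma^*$. Multiplying on the right by $K^*$ gives $v^*M^{-1}\Gamma\Pi=v^*\Pi\mu$. So the polynomials $v^*M^{-1}(\adj K)\Pi$ and $(\det K)v^*\Pi$ agree on $\supp\mu$. Their degree is at most $d$, so they are equal, and $v^*M^{-1}g(\zeta)\Pi=v^*\Pi$. Multiplying \eqref{eq:dagger} by $v^*M^{-1}$ now leaves $v^*M^{-1}g(\zeta)a\nu=0$. By regularity $v^*aS=0$, hence $av=0$.
\end{proof}

\begin{lemma}\label{lem:nopole}
$K_k(s)$ is invertible for every real $s$.
\end{lemma}

\begin{proof}
The solution $\nu^1$ is positive, and it is non-zero by \eqref{eq:corner}. The resolvent identity gives $\nu^1_k=\frac i2(\Gamma_k-\Gamma_k^*)$, so $\Pi^1_k=\im\omega_k$. Suppose $K_k(s)v=0$ with $v\ne0$. Then $v^*\Pi_k^1v=0$. By \eqref{eq:PiQ} and Lemma \ref{lem:positive}, $a_jv=0$ for all $j\ne k$. By \eqref{eq:Sigma}, $bv=\omega_kv=sa_kv$. Lemma \ref{lem:irred} applied to $\bC v$ gives $d=1$. But then $a_j=0$ for all $j\ne k$, contrary to (H).
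\end{proof}

Every solution therefore has the form $\nu_k=g_k\Pi_kg_k^*\,\mu_k$. We define
\begin{equation}\label{eq:o}
o(s,t)=-\frac1{\pi\rho(t)}\im\,e^*\bigl(\omega_1(t)-sa_1\bigr)^{-1}e=\frac{e^*g_1(s)\Pi_1^1g_1(s)^*e}{\pi\rho(t)} .
\end{equation}
By \eqref{eq:corner}, this function satisfies \eqref{eq:overlap}.

\begin{proposition}\label{prop:rankone}
For regular $t$ and $q,q'\in\cR$,
\[
\lim_{\eta\to0}\eta\,\varphi(q'\,r\,q\,r^*)=\pi\rho(t)\,h_q(t)\,h_{q'}(t).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:corner} and linearity, it suffices to show that $B_q$ is a multiple of $B_1$ when $q=q^*$. Each $Q_k^1$ is positive definite on the range of $a_k$, and $Q_k^q$ vanishes on $\ker a_k$. So there is a largest $\lambda\in\bR$ such that $Q_k^q-\lambda Q_k^1\ge0$ for all $k$. By \eqref{eq:PiQ}, the solution $\nu^q-\lambda\nu^1$ has $\Pi_k\ge0$, and hence is positive. By maximality of $\lambda$, it has $\ker Q_k\ne\ker a_k$ for some $k$. By Lemma \ref{lem:positive}, it is zero.

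Thus $B=B_{q-\lambda}$ vanishes on all one-variable polynomials. Suppose $B(w)=0$ for a reduced product $w$ not starting with $x_k$. By \eqref{eq:star}, the measure $f\mapsto B(f(x_k)w)$ is annihilated by $K_k^*$, so it is zero by Lemma \ref{lem:nopole}. Induction on the length gives $B=0$.
\end{proof}

\subsection{Two consequences.}
Let $p_{\rm ac}$ be the spectral projection of $y$ corresponding to the absolutely continuous part of $\mu_y$.

\begin{proposition}\label{prop:comm}
For $q\in\cR$, the element $p_{\rm ac}(q-h_q(y))$ lies in the $L^2$-closure of $\{[y,w]:w\in\cR\}$.
\end{proposition}

\begin{proof}
The operator $[y,\cdot\,]$ on $L^2(\mathcal A)$ is bounded and selfadjoint. Let $q_0$ be the projection of $q$ onto its kernel. Then $p_{\rm ac}(q-q_0)$ lies in the closure of its range, so it suffices to show that $p_{\rm ac}q_0=p_{\rm ac}h_q(y)$.

Let $\varpi$ be the joint spectral measure of left and right multiplication by $y$ at the vector $q$. Then
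\[
\eta\,\varphi(q^*rqr^*)=\int\frac{\eta\,d\varpi(s,s')}{(t+i\eta-s)(t-i\eta-s')}.
\]
The $L^1(dt)$-norm of the integrand is at most $\pi$, and tends to $0$ if $s\ne s'$. So the off-diagonal part of $\varpi$ contributes a term that tends to $0$ in $L^1(dt)$. The diagonal part is the spectral measure of $y$ at $q_0$. Its contribution tends almost everywhere to $\pi$ times the density of that measure. By Proposition \ref{prop:rankone} this density is $|h_q|^2\rho$ on $\cE$. Hence $\|p_{\rm ac}q_0\|_2=\|p_{\rm ac}h_q(y)\|_2$. The second vector is the projection of the first onto $L^2(W^*(y))$, so they are equal.
\end{proof}

Write $\delta_2P=\sum_\alpha P_\alpha'\otimes P_\alpha''$, and let $(p_r,q_r)_r$ be the list of all pairs $(P_\alpha'P_\beta'^*,\ P_\beta''^*P_\alpha'')$.

\begin{proposition}\label{prop:sigma}
At every regular $t$ one has $\sigma(t):=\sum_rh_{p_r}(t)h_{q_r}(t)>0$.
\end{proposition}

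\begin{proof}
Let $\nu=\nu_2^1=g\Pi g^*\mu_2$. Its entries are $\nu[f]_{jl}=\pi\rho\,h_{V_l^*f(x_2)V_j}$. By \eqref{eq:deltaP},
\begin{align*}
\pi^2\rho^2\sigma&=\iint(s-s')^2\Tr\bigl(d\nu(s)\,a_2\,d\nu(s')\,a_2\bigr)\\
&=\iint(s-s')^2\bigl\|\Pi^{1/2}g(s)^*a_2\,g(s')\Pi^{1/2}\bigr\|_{\HS}^2\,d\mu_2(s)\,d\mu_2(s').
\end{align*}
Suppose this vanishes, and fix $s\in\supp\mu_2$. The polynomial $s'\mapsto\Pi g(s)^*a_2\adj K_2(s')\Pi$ has degree less than $d$ and at least $d$ zeros, so it is zero. It follows that $Sa_2S=0$. This is impossible, since $S$ is invertible and $a_2\ne0$.
\end{proof}

\section{Relation to matrix denoising}\label{sec:transfer}

Put $\cG(z)=(z-Y)^{-1}$, $m_q(z)=\tr(q\,\cG(z))$ and $m=m_1$. The trace norm $\|\cdot\|_1$ and the Hilbert--Schmidt norm $\|\cdot\|_{\HS}$ of matrices are not normalized.

\begin{proposition}\label{prop:transfer}
Let $q\in\cR$ and $\eta_N\to0$, and put $T=(i-N(Y-t))^{-1}$. Then
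\[
\sup_{0<\eta\le\eta_N}\bigl|m_q(t+i\eta)-h_q(t)m(t+i\eta)-c_q(t)\bigr|
\quad\text{and}\quad\bigl\|T(q-h_q(t))T\bigr\|_1
\]
tend to $0$ in measure, with respect to the product of $\bP$ and Lebesgue measure on $\cE$.
\end{proposition}

\begin{proof}
Let $\eps>0$. Approximate $1-p_{\rm ac}$ in $L^2$ by $\chi(y)$, where $\chi$ is continuous and $|\supp\chi|<\eps$. Approximate $p_{\rm ac}h_q(y)$ by a polynomial $f(y)$, so closely that $|f-h_q|<\eps$ on $\cE$ outside a set of measure $\eps$. By Proposition \ref{prop:comm} we can arrange that
\begin{equation}\label{eq:decomp}
q=\chi(y)q+f(y)+[y,w]+r_\infty,\qquad w\in\cR,\quad\|r_\infty\|_2<\eps .
\end{equation}
Define $r_N$ by the same formula with $X,Y$ in place of $x,y$. Then $\tr|r_N|^2\to\|r_\infty\|_2^2$ in probability. Fix $t\notin\supp\chi$.

The commutator has zero trace against $\cG(z)$, so
\begin{gather*}
m_q(z)-f(z)m(z)=\Psi_N(z)+\tr(r_N\cG(z)),\\
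\Psi_N(z)=\tr\Bigl(\frac{\chi(Y)}{z-Y}\,q\Bigr)-\tr\frac{f(z)-f(Y)}{z-Y}.
\end{gather*}
The same identity holds in $\mathcal A$, and $\Psi_N$ converges in probability to its free counterpart, uniformly near $t$. The remainders $\tr(r_N\cG(z))$ and $\varphi(r_\infty(z-y)^{-1})$ are Cauchy transforms of measures of total variation at most $\eps+o(1)$. Apply \eqref{eq:weak} to these, and to $m$ and $G$. Outside a set of measure $C\sqrt\eps+o(1)$, and for all $\eta$, the remainders are at most $\sqrt\eps$ and $|m|,|G|\le\eps^{-1/2}$. Subtracting the two identities bounds the first quantity by $C\sqrt\eps+o(1)$ there.

Off the same set, $\|T\|_{\HS}^2=|\im m(t+i/N)|\le\eps^{-1/2}$, and so $\|T\|_1=O(\sqrt N)$. Also $\|T(Y-t)\|\le1/N$. Therefore $T\chi(Y)qT$, $T(f(Y)-f(t))T$ and $T[Y,w]T$ have trace norm $O(N^{-1/2})$. The rest of $T(q-h_q(t))T$ has trace norm at most
\[
|f(t)-h_q(t)|\,\|T\|_{\HS}^2+\|Tr_N\|_{\HS}\|T\|_{\HS}.
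\]
Finally $\int_\bR\|Tr_N\|_{\HS}^2\,dt=\pi\tr|r_N|^2$. Thus $\|Tr_N\|_{\HS}\le\eps^{3/4}$ outside a set of measure $C\sqrt\eps+o(1)$, and the second quantity obeys the same bound as the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bayes}]
Here we can take $\chi=0$ in \eqref{eq:decomp}. The law of $X$ is invariant under simultaneous conjugation. Hence $\bE[w(X)\mid Y]$ has an equivariant version, and that version commutes with $Y$. The optimal estimator is therefore $\bE[q(X)\mid Y]=f(Y)+\bE[r_N\mid Y]$. In the limit, its root mean square error is within $\eps$ of $\|q-f(y)\|_2$. Since $\|f(y)-h_q(y)\|_2<\eps$, the claim follows.
\end{proof}

\section{The loop equation and a local law}\label{sec:loop}

\subsection{Integration by parts.}
Let $H$ run over an orthonormal basis of the Hermitian matrices, so that $\sum_HH_{ab}H_{cd}=\delta_{ad}\delta_{bc}$. Let $\partial_H$ be the derivative along $U_2\mapsto e^{-i\eps H}U_2$. Then $\partial_HY=i\sum_\alpha P_\alpha'HP_\alpha''$, and this matrix is Hermitian. Consequently
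\begin{equation}\label{eq:cov}
\sum_H(\partial_HY)_{ab}(\partial_HY)_{cd}=\sum_r(p_r)_{ad}(q_r)_{cb},\qquad
\frac1N\sum_H\partial_H^2Y=\sum_l\tr(p_l')\,q_l',
\end{equation}
for finitely many polynomials $p_l',q_l'$ independent of $N$. For a smooth matrix-valued function $A$ of the unitaries, put
\[
\cD_A=\frac1N\sum_H\Tr(A\,\partial_HY)\,\partial_H,\qquad
\dv A=\frac1N\sum_H\partial_H\Tr(A\,\partial_HY).
\]
By invariance of Haar measure, every $C^1$ function $\Phi$ satisfies
\begin{equation}\label{eq:ibp}
\bE[\Phi\dv A+\cD_A\Phi]=0 .
\end{equation}
Note that $\sum_H|\Tr(A\,\partial_Hq)|^2\le C_q\|A\|_{\HS}^2$ for $q\in\cR$. For bounded $z$ with $\im z=\eta\in(0,1]$, Cauchy--Schwarz then gives
\begin{equation}\label{eq:grad}
|\cD_A\phi|\le\frac{C_q}{N^2\eta}\|A\|_{\HS}\|\cG(z)\|_{\HS}
\qquad\text{for }\phi=m_q(z),\ \overline{m_q(z)},\ \tr q .
\end{equation}

For $A=\cG(z)/N$, \eqref{eq:cov} gives
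\[
\cS(z):=\dv A=\sum_rm_{p_r}(z)m_{q_r}(z)+\sum_l\tr(p_l')\,m_{q_l'}(z).
\]
Since $\bE\,\cS(z)=0$, we have $\sum G_{p_r}G_{q_r}+\sum\varphi(p_l')G_{q_l'}=0$ off the real line. By \eqref{eq:cq}, the two distinct numbers $G(t\pm i0)$ are thus roots of the polynomial in $\zeta$ on the left below. Its leading coefficient is $\sigma(t)$, so at every regular $t$,
\begin{multline}\label{eq:quad}
\sum_r(h_{p_r}\zeta+c_{p_r})(h_{q_r}\zeta+c_{q_r})+\sum_l\varphi(p_l')(h_{q_l'}\zeta+c_{q_l'})\\
=\sigma(t)\,(\zeta-G(t+i0))(\zeta-G(t-i0)).
\end{multline}

\subsection{Reduction to one sequence of energies.}\label{sub:red}
Let $\cF$ consist of the polynomials $1,p_r,q_r,q_l',V_j^*V_l,V_j^*x_1V_l$, and put $\mathbf m=(m_q)_{q\in\cF}$. Choose $\eta_N\to0$ so slowly that $N\eta_N\to\infty$ and $m(t+i\eta_N)\to G(t+i0)$ in measure.

Suppose that the limit in Theorem \ref{thm:main} is not zero. Then, for some $\delta>0$ and along a subsequence, the integrand exceeds $\delta$ on a set of measure greater than $\delta$. Discard a fixed set of measure $\delta/2$, outside which $t$ is regular and the quantities
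\[
h_q,\ c_q\ (q\in\cF),\quad G(t+i0),\quad1/\rho,\quad1/\sigma,\quad M^{-1},\quad\max_{|s|\le\sup_N\|D_1\|}\|g_1(s)\|
\]
are bounded. By Proposition \ref{prop:transfer} and Markov's inequality, we can pick remaining energies $t_N$ at which all the errors above tend to $0$ in probability, and indices $\ell_N$ for which the distance exceeds $\delta$.

Along a further subsequence $s_{\ell_N}\to s$, and the values at $t_N$ of $h_q$, $c_q$, $\rho$, $\sigma$, $M$, $\omega_1$ converge. We denote the limits by the same letters. We also write $G(t_N+i0)\to\gamma=\theta-i\pi\rho$ and $o(s_{\ell_N},t_N)\to o_*$. Then $\rho,\sigma>0$, and $M$ and $\omega_1-sa_1$ are invertible. Put
\[
\hat Y=N(Y-t_N),\qquad T_w=(w-\hat Y)^{-1},\qquad T=T_i .
\]
We have $m(t_N+i\eta_N)\to\gamma$ in probability and, for $q\in\cF$,
\begin{equation}\label{eq:good}
\sup_{0<\eta\le\eta_N}|(m_q-h_qm)(t_N+i\eta)-c_q|\to0,\qquad\|T(q-h_q)T\|_1\to0
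\end{equation}
in probability. It remains to show that a subsequence of $\Theta_{N,t_N,\ell_N}$ converges in law to $\mathrm{Sine}[o_*]$, since this is a contradiction. Below, $o(1)$ refers to convergence in probability.

\begin{lemma}\label{lem:local}
For every $\eps\in(0,1)$,
\[
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\ \bP\Bigl(\sup_{\Lambda/N\le\eta\le\eta_N}|m(t_N+i\eta)-\gamma|>2\eps\Bigr)=0 .
\]
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be smooth and compactly supported, with $\psi(\mathbf m)=1$ whenever $|m-\gamma|\le2$ and all $|m_q-h_qm-c_q|\le1$. Apply \eqref{eq:ibp} with $A=\cG(z)/N$ and $\Phi=\psi(\mathbf m(z))\overline{\cS(z)}$, where $z=t_N+i\eta$. Since $\|\cG(z)\|_{\HS}^2=N|\im m(z)|/\eta$, the bound \eqref{eq:grad} gives
\[
\bE\bigl[\psi(\mathbf m(z))\,|\cS(z)|^2\bigr]\le C(N\eta)^{-2}.
\]
By the resolvent identity, for $\vartheta\eta\le\eta'\le\eta$ we have
\[
|m(t_N+i\eta')-m(t_N+i\eta)|\le(\vartheta^{-1}-1)\,|m(t_N+i\eta)|.
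\]
Choose $\vartheta<1$ with $(\vartheta^{-1}-1)(|\gamma|+1)\le\eps$, and consider the grid of points $\eta=\vartheta^j\eta_N\ge\Lambda/N$. With probability at least $1-C_\eps\Lambda^{-2}$, we have $\psi|\cS|^2\le(\pi\rho\sigma\eps/2)^2$ on the whole grid.

On this event, suppose $|m-\gamma|\le\eps$ at one grid point. Then $|m-\gamma|\le2\eps$ down to the next one. There $\psi=1$ and $\cS=\sigma(m-\gamma)(m-\bar\gamma)+o(1)$, by \eqref{eq:good} and \eqref{eq:quad}, with an error uniform over the grid. Since $\im m<0$, we have $|m-\bar\gamma|\ge\pi\rho$. So $|m-\gamma|\le\eps$ again. The induction starts at $\eta_N$.
\end{proof}

\section{The eigenvalues}\label{sec:eig}

\begin{notation-and-remark}
Let $\Xi_N$ be the counting measure of the eigenvalues of $\hat Y$, and put $\fm_N(w)=\Xi_N(\kappa_w)=m(t_N+w/N)$. For fixed $\Lambda>0$ and bounded $w$, the Cauchy transform $F$ of a positive measure satisfies
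\begin{equation}\label{eq:harnack}
|F(w)|\le C\,|F(i\Lambda)|\,/\,|\im w| .
\end{equation}
By Lemma \ref{lem:local}, the functions $\fm_N$ are therefore tight. Along a subsequence, $(\fm_N,\Xi_N)$ converges in law to a pair $(\fm,\Xi)$, for locally uniform and vague convergence. Here $\Xi$ is the measure in the Nevanlinna representation of $-\fm$, and it is integer-valued. By Lemma \ref{lem:local}, $\fm(i\Lambda)\to\gamma$ almost surely as $\Lambda\to\infty$. Sums over the points of $\Xi$ are taken with multiplicity.
\end{notation-and-remark}

\begin{lemma}\label{lem:pv}
Almost surely, $\Xi^\Lambda:=\Lambda^{-1}\sum_\xi\delta_{\xi/\Lambda}$ tends vaguely to $\rho\,d\xi$ as $\Lambda\to\infty$, and $\fm(w)-\sum_{|\xi|<\Lambda}\kappa_w(\xi)\to\theta$ uniformly on bounded subsets of $\bC$.
\end{lemma}

\begin{proof}
By Vitali's theorem, $\fm(\Lambda\,\cdot\,)\to\gamma$ locally uniformly on $\bC^+$. This gives the first claim. Moreover the measures $(1+u^2)^{-1}d\Xi^\Lambda(u)$ converge weakly, because their masses $|\im\fm(i\Lambda)|$ tend to $\pi\rho$. The Nevanlinna representation of $\fm$ has no linear term, as $\fm(i\Lambda)$ is bounded. Hence
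\[
\fm(w)-\sum_{|\xi|<\Lambda}\kappa_w(\xi)=\re\fm(i\Lambda)+\int\Bigl(\frac{1_{|u|\ge1}}{w/\Lambda-u}+\frac u{1+u^2}\Bigr)d\Xi^\Lambda(u).
\]
The integrand times $1+u^2$ converges uniformly to a bounded odd function with two jumps. So the integral tends to $0$.
\end{proof}

Call $\Phi$ \emph{admissible} if it is a smooth function of $\fm(i)$ and of finitely many $\Xi(f)$ with real $f\in C_c^\infty(\bR)$, and vanishes for large $|\fm(i)|$. On its support all these variables are bounded. Define $D_g\Phi$ by the chain rule from $D_g\,\Xi(f)=\Xi(f'g)$. In this rule the real and imaginary parts of $\fm(i)$ count as the statistics of $\re\kappa_i$ and $\im\kappa_i$.

\begin{proposition}\label{prop:loop}
For admissible $\Phi$ and non-real $w$,
\[
\bE\bigl[\Phi\cdot\bigl((\fm(w)-\theta)^2+\pi^2\rho^2\bigr)+D_{\kappa_w}\Phi\bigr]=0 .
\]
\end{proposition}

\begin{proof}
Use \eqref{eq:ibp} with $A=T_w=\cG(z)/N$, where $z=t_N+w/N$. As test function take $\Phi_N\,\psi(\mathbf m(t_N+i/N))$. Here $\Phi_N$ is $\Phi$ evaluated at $(\fm_N,\Xi_N)$, and $\psi$ is a smooth cutoff equal to $1$ on a large ball. Since $T_w-T=(i-w)TT_w$, we have
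\[
|\Tr(B(T_w-T))|\le C_w\|TBT\|_1\qquad\text{for every matrix }B.
\]
With $B=q$, this shows that $\cS(z)$ is bounded on the support of the cutoff. With $B=q-h_q$, together with \eqref{eq:good} and \eqref{eq:quad}, it shows that
\[
\cS(z)=\sigma(\fm_N(w)-\gamma)(\fm_N(w)-\bar\gamma)+o(1).
\]
Each statistic in $\Phi_N$ comes from an $f$ with $|f'(\xi)|\le C/(1+\xi^2)$. So $f'(\hat Y)=T\beta T$ for a bounded function $\beta$ of $\hat Y$, and $T_w$ is $T$ times such a function. By \eqref{eq:cov}, and by \eqref{eq:good} used twice,
\[
\cD_A\,\Xi_N(f)=\sum_r\Tr\bigl(\beta\,Tp_rT_wq_rT\bigr)=\sigma\,\Xi_N(f'\kappa_w)+o(1).
\]
This term is bounded by $C\|T\|_{\HS}^2\le C|\fm_N(i)|$. The term in which $\cD_A$ acts on the cutoff is bounded, by \eqref{eq:grad}.

If the ball is large enough, then by \eqref{eq:good}, with probability tending to one, $\psi=1$ and $\nabla\psi=0$ whenever $(\fm_N,\Xi_N)$ is in the support of $\Phi$. We may thus pass to the limit by bounded convergence. The statistics $\Xi_N(f'\kappa_w)$ converge because $f'\kappa_w=O(|\xi|^{-3})$. Finally divide by $\sigma$.
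\end{proof}

\begin{proposition}\label{prop:sine}
The configuration $\{\rho\xi:\xi\in\Xi\}$ is the sine process.
\end{proposition}

\begin{proof}
{\em Conditioning.} Let $I=(-\Lambda,\Lambda)$, where $\Lambda$ is such that $\Xi(\{\pm\Lambda\})=0$ almost surely. Let $\xi_1,\ldots,\xi_k$ be the points in $I$, in random order. By Lemma \ref{lem:pv}, the principal value $e^{\mathsf W(\xi)}=\prod_{p\in\Xi\setminus I}(1-\xi/p)^2$ is well defined on $I$. For $g\in C_c^\infty(I)$, integrate Proposition \ref{prop:loop} against $\lambda_g$. This is allowed by \eqref{eq:harnack}. By Lemma \ref{lem:pv} and Review \ref{rev:HS}, the expression
\begin{equation}\label{eq:dlr}
\Phi\cdot\Bigl(\sum_{j,l\le k}g[\xi_j,\xi_l]+\sum_{j\le k}g(\xi_j)\mathsf W'(\xi_j)\Bigr)+\sum_{j\le k}g(\xi_j)\,\partial_j\Phi
\end{equation}
has mean zero.

We may multiply $\Phi$ by any smooth function of statistics $\Xi(f)$ with $f'g=0$, and these are annihilated by $D_g$. They determine $k$ and $\Xi\setminus I$. So \eqref{eq:dlr} has mean zero for the conditional law $\varpi$ of $(\xi_1,\ldots,\xi_k)$ given $k$ and $\Xi\setminus I$. Given these data, $\fm(i)$ is bounded by Lemma \ref{lem:pv}, so the support condition on $\Phi$ can be dropped. Using countable dense families, we conclude that almost surely \eqref{eq:dlr} has $\varpi$-integral zero for all $g\in C_c^\infty(I)$ and all smooth functions $\Phi$ of smooth linear statistics of $\xi_1,\ldots,\xi_k$. These statistics include the power sums, which separate unordered $k$-tuples.

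\smallskip
{\em Identification of $\varpi$.} The measure $\varpi_0=\prod_{j<l}(\xi_j-\xi_l)^2\prod_je^{\mathsf W(\xi_j)}d\xi$ satisfies the same identities, by integration by parts. Near a point with distinct coordinates, the power sums are local coordinates, and $g$ can be chosen to move one coordinate only. Hence the distribution $\varpi/\varpi_0$ has zero gradient there. By symmetry, and because the ordered chamber is connected, $\varpi=c\,\varpi_0+\varpi_1$. Here $\varpi_1\ge0$ is carried by the tuples with a repeated coordinate, and it satisfies the identities too.

Suppose $\varpi_1\ne0$. Pick a point of its support with the largest number of distinct coordinates, and a value $\xi_*$ which occurs in it $\alpha\ge2$ times. At nearby points of the support, the $\alpha$ coordinates near $\xi_*$ coincide. Let $\Phi\ge0$ be a symmetric bump function around the chosen point. Let $\chi\in C_c^\infty(I)$ equal $1$ near $\xi_*$ and $0$ near the other coordinates, and put $\bar\xi=\alpha^{-1}\sum_j\xi_j\chi(\xi_j)$.

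Subtract the identity for $(\Phi\bar\xi,\chi)$ from the one for $(\Phi,\xi\chi)$. On the relevant part of the support, $(\xi-\bar\xi)\chi$ vanishes at every $\xi_j$. Only the $\alpha^2$ divided differences inside the cluster and the term $D_\chi\bar\xi=1$ survive. Thus $(\alpha^2-1)\int\Phi\,d\varpi_1=0$, a contradiction.

\smallskip
{\em Conclusion.} We have shown that $\Xi$ is simple, and that its conditional law in $I$ is \eqref{eq:ope}. By Lemma \ref{lem:pv}, the configuration $\rho\,\Xi$ almost surely satisfies the hypotheses of Review \ref{rev:KM}. So its conditional Laplace functionals converge almost surely, as $\Lambda\to\infty$, to those of the sine process. Now take expectations.
\end{proof}

\section{The overlaps}\label{sec:vec}

Put $u=u_{\ell_N}$ and
\[
\Omega_N=\sum_jN|\langle u,v_j\rangle|^2\,\delta_{N(\lambda_j-t_N)},\qquad
\fn_N(w)=\Omega_N(\kappa_w)=u^*\cG(t_N+w/N)u .
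\]
Let $\gamma'=e^*(\omega_1-sa_1)^{-1}e$. By \eqref{eq:o}, $\im\gamma'=-\pi\rho\,o_*$.

\begin{lemma}\label{lem:iso}
$\fn_N(i\Lambda)\to\gamma'$ in probability, as $N\to\infty$ and then $\Lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $\eta=\Lambda/N$ with $\Lambda\ge1$. Let $\sR$ be $L(t_N+i\eta)^{-1}$ evaluated at $X$, viewed as a $d\times d$ array of $N\times N$ blocks. Define blockwise
\[
M_N=\tr\sR,\qquad\Gamma_N=\tr(X_1\sR),\qquad\sg=u^*\sR u,
\]
so that $\fn_N(i\Lambda)=e^*\sg e$, and put
\[
Z=M_N-\sg\,(1+a_1\Gamma_N-s_{\ell_N}a_1M_N).
\]
By \eqref{eq:schur}, \eqref{eq:good} and Lemma \ref{lem:local}, $(M_N,\Gamma_N)$ converges in the iterated limit. There $M_N\to M$, and the bracket tends to the invertible matrix $(\omega_1-sa_1)M$. So it suffices to show that $Z\to0$. Put $\mathsf a=1+\|\sg\|$. Let $\psi(M_N,\Gamma_N)\ge0$ be a smooth cutoff, equal to $1$ near the limit, with support so small that $\mathsf a\le C(1+\|Z\|_{\HS})$ on it for large $N$.

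In this proof, $\partial_H$ is the derivative along $U_1\mapsto e^{-i\eps H}U_1$. Thus $\partial_Hu=-iHu$ and $\partial_HX_1=i[X_1,H]$. From $\sum_HHBH=\Tr B$ we get
\[
\sum_H\partial_H(u^*\sR Hu)=iNZ .
\]
Write $\partial_H\phi=\Tr(A_\phi H)$ for a smooth function $\phi$. Integration by parts then gives
\begin{equation}\label{eq:isoibp}
\bE[\phi\,Z_{jl}]=\frac iN\,\bE[u^*\sR_{jl}A_\phi u].
\end{equation}

By \eqref{eq:schur}, $\im\sg_{jj}=-\eta\|\cG V_j^*u\|^2$. Hence every block $B$ of $\sR$ or $\sR^*$ satisfies
\[
\|B\|\le C/\eta,\qquad\|Bu\|^2\le C\mathsf a/\eta,\qquad|u^*Bu|\le\mathsf a .
\]
If $\phi$ is an entry of $\sg$ or $\sg^*$, then $A_\phi$ is a fixed linear combination of terms $[B,uu^*]$ and $[Buu^*B',X_1]$. As $X_1u=s_{\ell_N}u$, we get $\|A_\phi u\|\le C\mathsf a^{3/2}\eta^{-1/2}$. If $\phi$ is an entry of $M_N$, $\Gamma_N$ or their adjoints, then $NA_\phi$ is a combination of commutators of $X_1$ with $B$, $BB'$ or $BX_1B'$. In that case $\|A_\phi u\|\le C\mathsf a^{1/2}N^{-1}\eta^{-3/2}$. So $N^{-1}|u^*\sR_{jl}A_\phi u|$ is at most $C\mathsf a^2/\Lambda$ in the first case, and at most $C\mathsf a/\Lambda^2$ in the second.

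The function $\phi=\psi\,\overline{Z_{jl}}/(1+\|Z\|_{\HS}^2)$ has derivatives $O(\mathsf a^{-2})$ in $\sg$ and $O(\mathsf a^{-1})$ in $M_N,\Gamma_N$. Summing \eqref{eq:isoibp} over $j,l$ therefore gives
\[
\bE\Bigl[\psi\,\frac{\|Z\|_{\HS}^2}{1+\|Z\|_{\HS}^2}\Bigr]\le\frac C\Lambda .\qedhere
\]
\end{proof}

By Lemma \ref{lem:iso} and \eqref{eq:harnack}, we may assume that $(\fn_N,\Omega_N)$ converges in law, jointly with $(\fm_N,\Xi_N)$, to a pair $(\fn,\Omega)$. Since $\Xi$ is simple, $\Omega=\sum_j\tau_j\delta_{\xi_j}$ with $\xi_j$ running over $\Xi$. It follows that $\Theta_{N,t_N,\ell_N}$ converges in law to $\sum_j\delta_{(\rho\xi_j,\tau_j)}$. Applying Lemma \ref{lem:iso} and Vitali's theorem along almost surely convergent subsequences, we also get
\begin{equation}\label{eq:mean}
\Omega((-\Lambda,\Lambda))\,/\,\Xi((-\Lambda,\Lambda))\to o_*\quad\text{in probability as }\Lambda\to\infty .
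\end{equation}

\begin{proposition}\label{prop:marks}
Given $\Xi$, the $\tau_j$ are independent exponential variables of mean $o_*$.
\end{proposition}

\begin{proof}
{\em A loop equation with marks.} We return to rotations of $U_2$, which fix $u$. Take $A=NT_wuu^*T_{w'}$ in \eqref{eq:ibp}, and let $z=t_N+w/N$, $z'=t_N+w'/N$. By \eqref{eq:cov},
\begin{align*}
\dv A&=\sum_r\bigl(m_{q_r}(z)+m_{q_r}(z')\bigr)\Tr(Ap_r)+\sum_l\tr(p_l')\Tr(Aq_l'),\\
\cD_A\,\Xi_N(f)&=\sum_rN\,u^*T_{w'}\,q_r\,f'(\hat Y)\,p_r\,T_wu,\\
\cD_A\,\fn_N(\zeta)&=\sum_r(Nu^*T_\zeta\,p_r\,T_wu)(Nu^*T_{w'}\,q_r\,T_\zeta u).
\end{align*}
Let $E_\Lambda$ be the spectral projection of $\hat Y$ on $[-\Lambda,\Lambda]$. For large $\Lambda$,
\[
N\|(1-E_\Lambda)T_wu\|^2\le C|\fn_N(i\Lambda)|/\Lambda,
\]
which is small by Lemma \ref{lem:iso}. For fixed $\Lambda$, \eqref{eq:good} gives $\|T(q-h_q)E_\Lambda\|=o(1)$. So each of the matrices $p_r,q_r,q_l'$ standing next to $A$ or to $T_wu$, $u^*T_{w'}$ above can be replaced by its scalar denoiser, at a cost $o(1)$.

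Now let $\Phi$ depend also on $\fn(i)$ and on finitely many $\Omega(f)$, and let it vanish for large $|\fm(i)|+|\fn(i)|$. The statistics $\Omega_N(f)$ are integrals of $\fn_N(\zeta)$ against $\lambda_f$, and $\cD_A\fn_N(\zeta)=O(|\im\zeta|^{-2})$ on the support of $\Phi$. The norm $\|A\|_{\HS}$ is bounded there. Passing to the limit with the same cutoff as in Proposition \ref{prop:loop}, and dividing by $\sigma$, we obtain
\begin{equation}\label{eq:marked}
\bE\bigl[\Phi\cdot(\fm(w)+\fm(w')+c)\,\Omega(\kappa_w\kappa_{w'})+D\Phi\bigr]=0 .
\end{equation}
Here $c$ is a constant. With $\alpha(\xi,\xi')=\kappa_w(\xi)\kappa_{w'}(\xi')$, the derivation $D$ is given by
\[
D\,\Xi(f)=\sum_jf'(\xi_j)\,\alpha(\xi_j,\xi_j)\,\tau_j,\qquad
D\,\Omega(f)=\sum_{j,l}f[\xi_j,\xi_l]\,\alpha(\xi_j,\xi_l)\,\tau_j\tau_l,
\]
and by the same formulas for $\fm(i)$ and $\fn(i)$.

\smallskip
{\em Moving only the marks.} Let $I=(-\Lambda,\Lambda)$, and let $\beta=f_1\otimes f_2-f_2\otimes f_1$ with $f_1,f_2\in C_c^\infty(I)$. Integrating \eqref{eq:marked} in $w$ and $w'$, we may take $\alpha(\xi,\xi')=(\xi-\xi')\beta(\xi,\xi')$. This kernel vanishes on the diagonal. So $D$ annihilates $\Xi$ and $\fm(i)$, and
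\[
D\tau_j=2\sum_l\beta(\xi_j,\xi_l)\,\tau_j\tau_l .
\]
By Lemma \ref{lem:pv} and Review \ref{rev:HS}, the factor multiplying $\Phi$ becomes $2\sum_{j,l}\beta(\xi_j,\xi_l)\tau_l$.

The derivation $D$ also annihilates the marks outside $I$, the sum $\Omega(I)$, and $\fn(i)-\Omega(\chi\kappa_i)$ for a fixed $\chi\in C_c^\infty(\bR)$ equal to $1$ on $I$. Condition on these and on $\Xi$, as in Proposition \ref{prop:sine}. Then $\fm(i)$ and $\fn(i)$ are bounded, so the support condition can be dropped. Let $\tau_1,\ldots,\tau_k$ be the marks in $I$. Choosing $f_1,f_2$ to isolate two points, we find that
\[
(\partial_{\tau_j}-\partial_{\tau_l})(\tau_j\tau_l\,\Phi)
\]
has conditional mean zero for all $j\ne l$ and every polynomial $\Phi$ in the marks.

Hence the conditional mean of $\prod_j\tau_j^{n_j}/n_j!$ depends only on $\sum_jn_j$. These are the moments of the uniform distribution on the simplex $\{\tau\ge0:\sum\tau_j=\Omega(I)\}$. As $\Lambda\to\infty$ we have $k\to\infty$, and $\Omega(I)/k\to o_*$ by \eqref{eq:mean}. Any fixed number of coordinates of a uniform point of this simplex then converge to independent exponential variables of mean $o_*$.
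\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $o$ is given by \eqref{eq:o}, and it has no real poles by Lemma \ref{lem:nopole}. By Propositions \ref{prop:sine} and \ref{prop:marks}, a subsequence of $\Theta_{N,t_N,\ell_N}$ converges in law to $\mathrm{Sine}[o_*]$. This is what was required in Subsection \ref{sub:red}.
\end{proof}

\end{document}
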